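\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\title{Strichartz estimates for convex dispersion relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\norm}[1]{\left\Vert{#1}\right\Vert}

\begin{document}

\maketitle

\begin{abstract}
\noindent We determine, apart from the endpoint, the $L^2$ Fourier restriction range of every convex hypersurface in $\R^n$ when $n\leq5$. In all dimensions, we show that Knapp's example gives the local $L^2\to L^p$ extension constant up to an arbitrarily small power whenever $p\geq3$. No smoothness, curvature or finite type condition is imposed. As a consequence we obtain Strichartz estimates for the wave equation associated to an arbitrary norm.
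\end{abstract}

\section{Introduction}\label{s:intro}

A Strichartz estimate bounds a spacetime norm of a dispersive wave by the $L^2$ norm of its data. We study such estimates when nothing is known about the dispersion relation except that it is convex. Suppose that $\Omega\subset\R^d$ is a convex body (a compact convex set with nonempty interior) and that $\phi:\Omega\to\R$ is convex and Lipschitz. The solutions of $i\partial_tu+\phi(D)u=0$ with frequencies in $\Omega$ are given by
\[U(t)f(x)=\int_\Omega e^{i(x\cdot\xi+t\phi(\xi))}f(\xi)\dd\xi,\]
and we ask for which exponents
\begin{equation}\label{est:strichartz}
\norm{U(t)f}_{L^q(\R;L^r(\R^d))}\lesssim\norm{f}_{L^2(\Omega)}.
\end{equation}
When $q=r=p$, this is the $L^2\to L^p$ extension estimate for the graph of $\phi$. Consider, for example, the Schr\"odinger case $\phi(\xi)=|\xi|^2$. By the work of P.~Tomas \cite{To}, E.~Stein and R.~Strichartz \cite{St}, the estimate holds exactly when $p\geq2+4/d$. The necessity of this condition comes from Knapp's example, in which $f$ is the characteristic function of a set where $\phi$ is nearly affine.

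Knapp's example makes sense for every convex hypersurface, and one would like to know whether it is always the only obstruction. Suppose that $\sigma$ is surface measure on the boundary of a convex body $\B\subset\R^n$. A \textit{cap of depth $\eta$} is the part of $\partial\B$ lying within distance $\eta$ of a supporting hyperplane. For smooth surfaces of finite type the answer is known.

\begin{theorem}[Bruna--Nagel--Wainger \cite{BNW}, Greenleaf \cite{Gl}, Iosevich \cite{Io}]\label{th:known}
Suppose that $\partial\B$ is smooth, that every tangent line has finite order of contact with it, and that $2<p<\infty$. Then $f\mapsto\widehat{f\sigma}$ is bounded from $L^2(\sigma)$ to $L^p(\R^n)$ if and only if all caps of depth $\eta$ have measure $O(\eta^{2/(p-2)})$.
\end{theorem}

The proof shows that $\widehat\sigma$ decays as fast as the caps shrink, and then applies the $TT^*$ method. This approach is not available for general convex surfaces. J.-G.~Bak, D.~McMichael, J.~Vance and S.~Wainger \cite{BMVW} showed that the pointwise bound of \cite{BNW} fails without the finite type condition, and J.~Green \cite{Gr} recovered it under a different geometric hypothesis. Convexity alone converts cap bounds into Fourier decay only up to order one, and a single edge can prevent faster decay (see Remark \ref{rem:edge}). Decay of order one leads to $p=4$, and we know of no earlier converse to Knapp's example for general convex hypersurfaces that reaches below this exponent. The uniform estimates of D.~Oberlin \cite{Ob} and M.~Fraccaroli \cite{Fr} concern affine measures rather than surface measure, and decoupling for convex sets without any regularity has been studied in the plane by H.~Roy \cite{Ro}.

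In this paper we go below $p=4$ by an argument that needs only some positive order of decay. The following definition records the information that Knapp's example detects.

\begin{definition}
Suppose that $\eta>0$. We say that a convex body $W\subseteq\Omega$ is \textit{$\eta$-flat} if $0\leq\phi-\ell\leq\eta$ on $W$ for some affine function $\ell$. Denote by $\Lambda(\eta)$ the supremum of the volumes of the $\eta$-flat bodies, and write
\[\alpha(\phi)=\sup\{a\geq0:\Lambda(\eta)=O(\eta^a)\},\qquad
\kappa_p(T)=\sup_{\eta\geq1/T}\Lambda(\eta)^{1-2/p}\,\eta^{-2/p}.\]
\end{definition}

Let $N_p(T)$ denote the norm of $f\mapsto U(t)f$ from $L^2(\Omega)$ to $L^p([-T,T]\times\R^d)$, and let $L$ be the product of the Lipschitz constant of $\phi$ and the diameter of $\Omega$. Our main results are the next two theorems.

\begin{theorem}\label{th:local}
Suppose either that $3\leq p<\infty$, or that $d\leq4$ and $2\leq p<\infty$. If $\epsilon>0$ then
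\[c\,\kappa_p(T)\leq N_p(T)^2\leq C(1+LT)^\epsilon\,\kappa_p(T)\qquad\forall T>0,\]
where the positive constants $c$ and $C$ depend only on $d$, $p$ and $\epsilon$.
\end{theorem}

\begin{theorem}\label{th:global}
Suppose that $2<r\leq q<\infty$ and write $\alpha$ for $\alpha(\phi)$.
\begin{enumerate}
\item[(i)] If $\frac1q<\min\{\alpha,2\}\left(\frac12-\frac1r\right)$ then the Strichartz estimate (\ref{est:strichartz}) holds.
\item[(ii)] If $\frac1q>\alpha\left(\frac12-\frac1r\right)$ then it fails.
\end{enumerate}
\end{theorem}

\begin{remark}
We always have $\alpha\leq d/2$ (see Lemma \ref{lem:flat}). So when $d\leq4$, the critical exponent in the extension problem is $2+2/\alpha$ for \textit{every} convex $\phi$. The same is true in any dimension if $\alpha\leq2$. Two cases are not settled here. One is the endpoint $p=2+2/\alpha$. The other is the range $2+2/\alpha<p\leq3$, which is nonempty only when $d\geq5$.
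\end{remark}

We prove Theorem \ref{th:local} by the broad--narrow method of J.~Bourgain and L.~Guth \cite{BG}. The usual decomposition into frequency caps is unsuitable, since $\nabla\phi$ may be constant on large sets and discontinuous elsewhere. We decompose in \textit{velocity} instead, using Macbeath regions of the Legendre transform of $\phi$. The pieces may be very irregular subsets of frequency space. However, they are disjoint, each lies in a flat body, and those whose velocities are close to a common line decouple.

Section \ref{s:prelim} collects some facts about flat bodies. Section \ref{s:multilinear} gives a multilinear estimate that requires no smoothness, and Section \ref{s:cells} constructs the velocity decomposition. These are combined in Section \ref{s:local} to give the local estimates, from which the global ones are deduced in Section \ref{s:global}. Section \ref{s:sharp} contains the lower bounds and explains where the method stops. Sections \ref{s:bodies} and \ref{s:wave} apply the results to convex bodies and to the wave equation.

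\section{Some preliminaries}\label{s:prelim}

In this section we describe the rescaling that is used throughout, and prove two lemmata about flat bodies. Write $n=d+1$, and let $\Omega_0$ be the set of interior points of $\Omega$ at which $\phi$ is differentiable. This set has full measure. We say that a function has \textit{spectrum in} a set if its Fourier transform vanishes almost everywhere outside that set. Until the end of Section \ref{s:local}, constants $c$ and $C$ depend only on $d$ and $p$, and any other dependence is shown by a subscript.

Suppose that $W$ is $\eta$-flat. Subtract $\ell$ from $\phi$, divide by $\eta$, and change $\xi$ by the affine map provided by John's theorem. We then have
\begin{equation}\label{eq:normalised}
\eta=1,\qquad B(0,1)\subseteq W\subseteq B(0,d),\qquad0\leq\phi\leq1\mbox{ on }W,
\end{equation}
and we say that $W$ has been \textit{normalised}.

\begin{lemma}\label{lem:flat}
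\begin{enumerate}
\item[(i)] If $W$ is $\eta$-flat then there is a point $\xi_0$ in $\Omega_0$ such that
\[0\leq\phi(\xi)-\phi(\xi_0)-\nabla\phi(\xi_0)\cdot(\xi-\xi_0)\leq C\eta\qquad\forall\xi\in W.\]
\item[(ii)] If $0<\eta'\leq\eta$ then $\Lambda(\eta')\geq c(\eta'/\eta)^{d/2}\Lambda(\eta)$. In particular, $\alpha(\phi)\leq d/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalise an $\eta$-flat body $W$. Then $\phi$ is $2$-Lipschitz on $B(0,\frac12)$, and any point of differentiability in this ball satisfies (i).

If $\rho\leq\frac18$ then the integral of $\phi(\xi+\rho e_j)+\phi(\xi-\rho e_j)-2\phi(\xi)$ over $B(0,\frac14)$ is at most $C\rho^2$, because it telescopes along lines parallel to $e_j$. So at some point $\xi$ all $d$ of these second differences are at most $C\rho^2$. The convex hull of the points $\xi\pm\rho e_j$ is then $C\rho^2$-flat and has volume $c\rho^d$. Taking $\rho=c(\eta'/\eta)^{1/2}$ proves (ii).
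\end{proof}

The second lemma gives the Fourier decay that follows from convexity alone. The argument is standard; compare \cite{BNW} and \cite{Gr}.

\begin{lemma}\label{lem:decay}
If $x\in\R^d$ and $t\neq0$ then
\[\left|\int_\Omega e^{i(x\cdot\xi+t\phi(\xi))}\dd\xi\right|\leq C\sum_{j\geq0}2^{-j}\Lambda(2^j/|t|).\]
In particular, the left-hand side is $O(|t|^{-\beta})$, uniformly in $x$, whenever $0<\beta<\min\{\alpha(\phi),1\}$.
\end{lemma}

\begin{proof}
Let $g(\xi)=\phi(\xi)+x\cdot\xi/t$ and $V(h)=|\{g\leq\min g+h\}|$. Then $V\leq\Lambda$, and the integral has the same modulus as $\int_{[0,\infty)}e^{ith}\dd V(h)$. The interval $[0,1/|t|]$ contributes at most $V(1/|t|)$.

By the Brunn--Minkowski inequality, $V^{1/d}$ is concave. Hence $V'=d\,V^{1-1/d}(V^{1/d})'$ is the product of a nondecreasing function and a nonincreasing one. Its supremum and total variation on $[h,2h]$ are therefore at most $CV(2h)/h$. Integrating by parts, we find that $[h,2h]$ contributes at most $CV(2h)/(|t|h)$. Now sum over $h=2^j/|t|$.
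\end{proof}

The induction in Section \ref{s:local} runs over the following objects.

\begin{definition}
Suppose that $W\subseteq\Omega$ is a convex body and that $\Theta\subseteq W\cap\Omega_0$ is measurable. We call $(\Theta,W)$ an \textit{$\eta$-block} if there is an affine function $\ell$ such that $0\leq\phi-\ell\leq\eta$ on $W$ and
\[|(\nabla\phi(\xi)-\nabla\ell)\cdot(y-y')|\leq3\eta\qquad\forall\xi\in\Theta\quad\forall y,y'\in W.\]
If $\delta>0$ then $\F_\delta(\Theta)$ denotes the space of functions in $L^2(\R^n)$ with spectrum in $\{(\xi,\tau):\xi\in\Theta,\ |\tau-\phi(\xi)|\leq\delta\}$.
\end{definition}

Normalisation turns an $\eta$-block into a $1$-block which satisfies (\ref{eq:normalised}) and has $|\nabla\phi|\leq2$ on $\Theta$. The associated affine map of the variables $(\xi,\tau)$ has Jacobian $J\approx\eta|W|$. It carries a function $F$ in $\F_\delta(\Theta)$ to a function $\widetilde F$ in the class $\F_{\delta/\eta}$ of the normalised block, and
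\begin{equation}\label{eq:rescale}
\frac{\norm{F}_p^2}{\norm{F}_2^2}=J^{1-2/p}\,\frac{\Vert\widetilde F\Vert_p^2}{\Vert\widetilde F\Vert_2^2}.
\end{equation}

\section{A multilinear estimate}\label{s:multilinear}

The multilinear restriction theorem of J.~Bennett, A.~Carbery and T.~Tao \cite{BCT} assumes bounds on second derivatives, which we do not have. We prove a version for graphs with small Lipschitz constant by the induction of Guth \cite{Gu} and I.~Bejenaru \cite{Be}. If $\zeta\in\R^n$ then $\zeta^{(j)}$ denotes $\zeta$ with its $j$th coordinate removed. Fix a Schwartz function $\omega$ on $\R$ with spectrum in $[-1,1]$ such that $|\omega|\geq1$ on $[-1,1]$.

\begin{lemma}\label{lem:lipschitz}
Suppose that $k\in\{2,3\}$, $k\leq n$, $b\geq1$, $0<\rho\leq1/\sqrt n$ and $0<\delta\leq1$. For $1\leq j\leq k$, suppose that $\gamma_j:\R^{n-1}\to\R$ is $\rho$-Lipschitz and that $F_j$ has spectrum in
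\[\{\zeta\in[-b-\delta,b+\delta]^n:|\zeta_j-\gamma_j(\zeta^{(j)})|\leq\delta\}.\]
Then
\[\Big\Vert\prod_{j=1}^kF_j\Big\Vert_{2/(k-1)}\leq C_{b,\rho}\,\delta^{-C/\log(1/\rho)}\prod_{j=1}^k\delta^{1/2}\norm{F_j}_2.\]
\end{lemma}

\begin{proof}
Write $s=2/(k-1)$, and let $A(\delta)$ be the best constant in $\norm{\prod F_j}_s\leq A(\delta)\prod\delta^{1/2}\norm{F_j}_2$. Bernstein's inequality shows that $A(\delta)\leq C_{b,\rho}$ if $\delta\geq\rho/3$. So it suffices to prove that
\begin{equation}\label{est:A}
A(\delta)\leq CA(\delta'),\qquad\delta'=3\delta/\rho,
\end{equation}
whenever $\delta\leq\rho/3$.

Let $R=\rho/\delta$. For $m$ in $\Z^n$, define $\chi_m(X)=\prod_{i=1}^n\omega(X_i/R-m_i)$, and let $\chi_{m,j}$ be this product without its $j$th factor. Then $\chi_mF_j$ satisfies the hypothesis with $\delta'$ in place of $\delta$. On the other hand, the spectrum of $\chi_{m,j}F_j$ lies in the set where
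\[|\zeta_j-\gamma_j(\zeta^{(j)})|\leq\delta+\rho\sqrt n/R=(1+\sqrt n)\delta.\]
By the Cauchy--Schwarz inequality in $\zeta_j$ and Plancherel's theorem, the squared $L^2$ norm of $\chi_{m,j}F_j$ on each hyperplane $\{X_j=\mbox{const}\}$ is at most $Ce_j(m)$, where $e_j(m)=\delta\norm{\chi_{m,j}F_j}_2^2$. Since $\delta'R=3$, we obtain
\[\delta'\norm{\chi_mF_j}_2^2\leq Ce_j(m).\]
Note that $e_j(m)$ depends only on $m^{(j)}$, and that its sum over $m^{(j)}$ is at most $C\delta\norm{F_j}_2^2$. Therefore
\begin{align*}
\Big\Vert\prod_jF_j\Big\Vert_s^s&\leq\sum_m\Big\Vert\prod_j\chi_mF_j\Big\Vert_s^s
\leq CA(\delta')^s\sum_m\prod_je_j(m)^{1/(k-1)}\\
&\leq CA(\delta')^s\prod_j\big(\delta\norm{F_j}_2^2\big)^{1/(k-1)}.
\end{align*}
The last step is the Loomis--Whitney inequality in $m_1,\ldots,m_k$, followed by H\"older's inequality in the remaining coordinates. This proves (\ref{est:A}).
\end{proof}

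From now on $K$ is a large number, which will be fixed in terms of $d$, $p$ and $\epsilon$. We write
\[h=1/K,\qquad\gamma=h/(32d).\]
Points $v_1,\ldots,v_k$ of $\R^d$ are called \textit{transversal} if each $v_j$, for $j\geq2$, is at distance at least $\gamma$ from the affine span of $v_1,\ldots,v_{j-1}$.

\begin{corollary}\label{cor:multilinear}
Suppose that $(\Theta,W)$ is a normalised block, that $k\in\{2,3\}$ and that $v_1,\ldots,v_k$ are transversal points with $|v_j|\leq2$. Suppose also that $\theta_j\subseteq\Theta$ and $|\nabla\phi-v_j|\leq K^{-4}$ on $\theta_j$. If $0<\delta\leq h$ and $F_j\in\F_\delta(\theta_j)$ then
\[\Big\Vert\prod_{j=1}^kF_j\Big\Vert_{2/(k-1)}\leq C_K\,\delta^{-C/\log K}\prod_{j=1}^k\delta^{1/2}\norm{F_j}_2.\]
\end{corollary}

\begin{proof}
The vectors $\nu_j=(-v_j,1)$ satisfy $|\nu_1\wedge\cdots\wedge\nu_k|\geq\gamma^2$. Take $\zeta_j=\nu_j\cdot(\xi,\tau)$ as the first $k$ coordinates in frequency space, and complete them with orthonormal coordinates on the orthogonal complement of the $\nu_j$. This change of variables has norm at most $C$, and its inverse has norm at most $CK^2$.

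If $\xi,\xi'\in\theta_j$ then convexity gives
\[|\phi(\xi)-\phi(\xi')-v_j\cdot(\xi-\xi')|\leq K^{-4}|\xi-\xi'|.\]
So any two points $\zeta$ and $\zeta'$ of the graph over $\theta_j$ satisfy $|\zeta_j-\zeta_j'|\leq CK^{-2}|\zeta-\zeta'|$. For large $K$, this part of the graph is thus contained in the graph of a $K^{-1}$-Lipschitz function of $\zeta^{(j)}$. Now apply Lemma \ref{lem:lipschitz} with $\rho=1/K$ and with $C\delta$ in place of $\delta$.
\end{proof}

\section{Velocity decompositions}\label{s:cells}

Throughout this section, $(\Theta,W)$ is a normalised block. We divide it into $h$-blocks and show that those with nearly collinear velocities decouple. Define
\[\psi(v)=\max_{\xi\in W}\big(v\cdot\xi-\phi(\xi)\big),\qquad D(\xi,v)=\phi(\xi)+\psi(v)-v\cdot\xi.\]
Then $\psi$ is convex and $d$-Lipschitz on $\R^d$, and $D\geq0$ on $W\times\R^d$. Write
\[M(v)=\{w\in\R^d:|w|\leq1,\ \psi(v+w)+\psi(v-w)-2\psi(v)\leq h\}\]
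and $M_a(v)=v+aM(v)$. The set $M(v)$ is convex and symmetric, and it contains $B(0,h/2d)$. These sets are a form of the Macbeath regions of convex geometry (see \cite{ELR}), and they have the usual stability property:
\begin{equation}\label{eq:macbeath}
\tfrac14M(v)\subseteq M(u)\subseteq4M(v)\qquad\forall u\in M_{1/8}(v).
\end{equation}
To see this, subtract from $\psi$ an affine function that supports it at $v$, so that $0\leq\psi\leq h$ on $M_1(v)$. If $u\in M_{1/2}(v)$ and $w\in\frac12M(v)$, then the second difference of $\psi$ at $u$ with step $w$ is at most $2h$. By convexity, $w/2\in M(u)$. This gives the first inclusion whenever $u\in M_{1/2}(v)$. If $u\in M_{1/8}(v)$, it follows that $v\in M_{1/2}(u)$, and the second inclusion is obtained by exchanging $u$ and $v$.

Choose a maximal family $\{v_z\}_{z\in Z}$ in the closed ball of radius $2$ such that the sets $M_{1/300}(v_z)$ are pairwise disjoint. Then $|Z|\leq CK^d$. By (\ref{eq:macbeath}), whenever $M_{1/8}(v)$ meets $M_{1/8}(v')$, each of $M(v)$ and $M(v')$ is contained in $16$ times the other. Maximality therefore implies that the sets $M_{1/16}(v_z)$ cover the ball, while a comparison of volumes gives
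\begin{equation}\label{eq:overlap}
\#\{z\in Z:M_{1/8}(v_z)\cap M_{1/8}(v)\neq\emptyset\}\leq C\qquad\forall v\in\R^d.
\end{equation}
Partition $\Theta$ into measurable sets $\Theta_z$, called \textit{cells}, with $\nabla\phi(\Theta_z)\subseteq M_{1/16}(v_z)$. Write $W_z=\{\xi\in W:D(\xi,v_z)\leq h\}$.

\begin{lemma}\label{lem:cells}
\begin{enumerate}
\item[(i)] If $\xi\in\Theta_z$ and $v\in M_{1/8}(v_z)$ then $D(\xi,v)\leq h$.
\item[(ii)] If $y,y'\in W$, $D(y,v)\leq h$, $D(y',v)\leq h$ and $w\in M(v)$, then $|w\cdot(y-y')|\leq3h$.
\item[(iii)] If $\theta$ is a measurable subset of $\Theta_z$ then $(\theta,W_z)$ is an $h$-block.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $u=\nabla\phi(\xi)$. Then $D(\xi,u)=0$, and $v-u\in\frac3{16}M(v_z)\subseteq M(u)$ by (\ref{eq:macbeath}). Hence
\[D(\xi,v)\leq D(\xi,v)+D(\xi,2u-v)=\psi(v)+\psi(2u-v)-2\psi(u)\leq h.\]
For (ii), observe that
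\[0\leq D(y,v+w)+D(y',v-w)\leq D(y,v)+D(y',v)+h-w\cdot(y-y'),\]
and that $M(v)$ is symmetric. Part (iii) follows from (i) and (ii) with $v=v_z$.
\end{proof}

If $E$ is a point or a line in $\R^d$, let $Z(E)$ be the set of $z$ for which $M_{1/8}(v_z)$ meets $E$. By the choice of $\gamma$, we have $z\in Z(E)$ whenever some point of $\nabla\phi(\Theta_z)$ lies within distance $\gamma$ of $E$. If $E$ is a point then $|Z(E)|\leq C$ by (\ref{eq:overlap}). The next proposition deals with lines. After a projection to the plane, its proof is the $L^4$ argument of C.~Fefferman and A.~C\'ordoba \cite{Co}, which A.~Seeger and S.~Ziesler \cite{SZ} adapted to arbitrary convex curves.

\begin{proposition}\label{prop:line}
Suppose that $2\leq p\leq4$ and that $E$ is a line. For each $z$ in $Z(E)$, suppose that $G_z$ has spectrum within distance $h$ of $\{(\xi,\tau):\xi\in\Theta_z,\ |\tau-\phi(\xi)|\leq h\}$. Then
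\[\Big\Vert\sum_{z\in Z(E)}G_z\Big\Vert_p^2\leq C(\log K)^2\sum_{z\in Z(E)}\norm{G_z}_p^2.\]
\end{proposition}

\begin{proof}
We may assume that $Z(E)$ is nonempty. Write $E=\{v_0+ae:a\in\R\}$, where $|e|=1$ and $|v_0|\leq3$. For each $z$ in $Z(E)$ choose a point $u_z=v_0+a_ze$ in $M_{1/8}(v_z)$; then $|a_z|\leq6$. Define $\lambda_z$ by
\[M(u_z)\cap\R e=[-\lambda_z,\lambda_z]e,\]
so that $h/2d\leq\lambda_z\leq1$. Choose $y_z$ in $W$ with $D(y_z,u_z)=0$.

Consider the projection $\pi(\xi,\tau)=(s,\mu)=(e\cdot\xi,\ \tau-v_0\cdot\xi)$, and write $(s_z,\mu_z)=\pi(y_z,\phi(y_z))$. Then $s_z$ is a subgradient at $a_z$ of the convex function $H(a)=\psi(v_0+ae)$. Moreover, the inequality $D(y_{z'},u_z)\geq0$ reads
\begin{equation}\label{eq:convex}
\mu_{z'}\geq\mu_z+a_z(s_{z'}-s_z).
\end{equation}

Divide $Z(E)$ into $O(\log K)$ classes, in each of which $\lambda\leq\lambda_z<2\lambda$ for some dyadic number $\lambda\leq1$. By the Cauchy--Schwarz inequality, it suffices to prove the estimate for one class with constant $C\log K$. Fix a class and write $w=h/\lambda$. By parts (i) and (ii) of Lemma \ref{lem:cells}, $\pi$ maps the spectrum of $G_z$ into the parallelogram
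\[R_z=\{(s,\mu):|s-s_z|\leq4w,\ |\mu-\mu_z-a_z(s-s_z)|\leq6h\}.\]

Next we thin out the class. By (\ref{eq:overlap}), an interval of length $\lambda/8$ contains at most $C$ of its points $a_z$. If $\lambda=1$, the class therefore has at most $C$ members and there is nothing to prove. Otherwise $\lambda_z<1$, so the second difference of $H$ at $a_z$ with step $\lambda_z$ equals $h$. Split the class into at most $C$ sequences, indexed by consecutive integers $i$, along which $a_{i+1}-a_i\geq2\lambda$. Convexity of $H$ then gives $s_{i+1}-s_{i-1}\geq h/\lambda_i\geq w/2$. After a further splitting into residue classes modulo $200$, we may assume that
\begin{equation}\label{eq:separated}
a_{i+1}-a_i\geq\lambda,\qquad s_{i+1}-s_i\geq50w.
\end{equation}

Let $2R_i$ be the concentric double of $R_i$. These parallelograms are pairwise disjoint. We claim that no point $(s,\mu)$ lies in more than $C\log K$ of the sets $2R_i+2R_j$, where $i\leq j$.

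Any such pair satisfies $|s_i+s_j-s|\leq16w$. So by (\ref{eq:separated}) the pairs are strictly nested, and at most one of them has $i=j$. Suppose that $(i,j)$ and $(i',j')$ are two of them, that $i'<i<j<j'$, and that both $a_j-a_i$ and $a_{j'}-a_{i'}$ belong to $[\Delta,2\Delta]$ for some $\Delta\geq\lambda$. All four slopes are then within $2\Delta$ of $a_i$, and $h\leq w\Delta$. Writing $m_l=\mu_l-a_is_l$, we obtain
\[\mu-a_is=m_i+m_j+O(w\Delta)=m_{i'}+m_{j'}+O(w\Delta).\]
But (\ref{eq:convex}) gives $m_{i'}\geq m_i$ and $m_{j'}\geq m_j+(a_j-a_i)(s_{j'}-s_j)$. Hence $s_{j'}-s_j\leq Cw$, and so $j'-j\leq C$. There are $O(\log K)$ dyadic values of $\Delta$, and the claim follows.

Suppose now that each $g_i$ has spectrum in $\pi^{-1}(2R_i)$. The claim and Plancherel's theorem give
\[\Big\Vert\sum_ig_i\Big\Vert_4^4\leq C\log K\sum_{i,j}\norm{g_ig_j}_2^2\leq C\log K\Big(\sum_i\norm{g_i}_4^2\Big)^2.\]
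Also, the $g_i$ are orthogonal in $L^2$. Let $P_i$ be the Fourier multiplier operator with symbol $\varphi_i\circ\pi$, where $\varphi_i$ is an affine image of a fixed bump function, equal to $1$ on $R_i$ and supported in $2R_i$. Each $P_i$ is convolution with a measure of mass at most $C$. So the map $(g_i)\mapsto\sum P_ig_i$ has norm at most $C(\log K)^{1/4}$ from $\ell^2(L^p)$ to $L^p$ when $p=2$ and when $p=4$. By interpolation the same holds in between. Since $P_iG_i=G_i$, the proof is complete.
\end{proof}

\section{Proof of the local estimates}\label{s:local}

We now prove the upper bound in Theorem \ref{th:local}; the lower bound is given in Section \ref{s:sharp}.

Suppose that $(\Theta,W)$ is a normalised block. Subdivide its cells into \textit{atoms} $\theta$ such that each set $\nabla\phi(\theta)$ has diameter at most $K^{-4}$, and fix a point $v_\theta$ in each of these sets. This can be done with at most $CK^{5d}$ atoms. If $F\in\F_\delta(\Theta)$, let $F_z$ and $F_\theta$ be the functions obtained by restricting $\widehat F$ to $\Theta_z\times\R$ and to $\theta\times\R$. Since the cells and the atoms both partition $\Theta$,
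\begin{equation}\label{eq:orthogonal}
\sum_z\norm{F_z}_2^2=\sum_\theta\norm{F_\theta}_2^2=\norm{F}_2^2.
\end{equation}

\begin{proposition}\label{prop:step}
Suppose that $3\leq p<\infty$, $0<\delta\leq h$ and $F\in\F_\delta(\Theta)$. Then
\[\norm{F}_p^2\leq C_K\,\delta^{1-C/\log K}\norm{F}_2^2+C(\log K)^2\Big(\sum_z\norm{F_z}_p^2+\sum_\theta\norm{F_\theta}_p^2\Big).\]
\end{proposition}

\begin{proof}
Let $k=3$ if $p\leq4$ and $k=2$ if $p>4$. Write $s=2/(k-1)$, so that $ks\leq p$. Tile $\R^n$ by cubes $Q$ of side $K$.

Fix $Q$, write $m_\theta=\sup_Q|F_\theta|$, and let $\theta_1$ be an atom for which $m_\theta$ is largest. Call $\theta$ \textit{significant} if $m_\theta\geq K^{-7d}m_{\theta_1}$. We say that $Q$ is \textit{broad} if there are significant atoms $\theta_2,\ldots,\theta_k$ such that $v_{\theta_1},\ldots,v_{\theta_k}$ are transversal, and \textit{narrow} otherwise. If $Q$ is narrow, then choosing atoms greedily produces an affine subspace $E$ of dimension $k-2$ such that $v_\theta$ is within distance $\gamma$ of $E$ for every significant $\theta$.

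Consider first the broad cubes. Each $F_\theta$ has spectrum in a ball of radius $C$. So if $P_\theta=|F_\theta|*(1+|\cdot|)^{-n-1}$, then $m_\theta\leq C_KP_\theta(X)$ for every $X$ in $Q$. It follows that
\[|F|^p\leq C_K\sum\prod_{j=1}^kP_{\theta_j}^{p/k}\]
on the union $Y$ of the broad cubes, where the sum is over all $k$-tuples of atoms with transversal velocities. Bernstein's inequality gives $\norm{P_\theta}_\infty\leq C\delta^{1/2}\norm{F}_2$. The class $\F_\delta(\theta)$ is invariant under translation and $s\geq1$, so Minkowski's inequality and Corollary \ref{cor:multilinear} give
\[\Big\Vert\prod_{j=1}^kP_{\theta_j}\Big\Vert_s\leq C_K\,\delta^{-C/\log K}\big(\delta^{1/2}\norm{F}_2\big)^k.\]
As $p/k\geq s$, we conclude that
\begin{equation}\label{est:broad}
\norm{F}_{L^p(Y)}^2\leq C_K\,\delta^{1-C/\log K}\norm{F}_2^2.
\end{equation}

Now suppose that $Q$ is narrow. Fix a Schwartz function $\chi$ with spectrum in the unit ball such that $|\chi|\geq1$ on the unit cube centred at the origin. Define $\chi_Q(X)=\chi((X-X_Q)/K)$, where $X_Q$ is the centre of $Q$. Every significant atom lies in a cell $\Theta_z$ with $z\in Z(E)$, and therefore
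\[F=\sum_{z\in Z(E)}F_z+F',\]
where $F'$ is a sum of terms $F_\theta$ with $\theta$ not significant. By Bernstein's inequality,
\[\norm{F'}_{L^p(Q)}\leq CK^{n/p}K^{5d}K^{-7d}m_{\theta_1}\leq C\norm{\chi_QF_{\theta_1}}_p.\]
If $k=3$ we apply Proposition \ref{prop:line} to the functions $\chi_QF_z$, while if $k=2$ we use the bound $|Z(E)|\leq C$. In both cases
\[\norm{F}_{L^p(Q)}^2\leq C(\log K)^2\Big(\sum_z\norm{\chi_QF_z}_p^2+\sum_\theta\norm{\chi_QF_\theta}_p^2\Big).\]
The sums here extend over all cells and all atoms, so they no longer depend on $E$. Take the $\ell^{p/2}$ norm over the narrow cubes, using Minkowski's inequality and the bound $\sum_Q|\chi_Q|^p\leq C$. Together with (\ref{est:broad}), this proves the proposition.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{th:local}]
Suppose first that $p\geq3$. Write $\delta=1/T$ and $\kappa=\kappa_p(T)$. For $j\geq0$, let $A_j$ be the best constant such that
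\[\norm{F}_p^2\leq A_j\,\delta\kappa\norm{F}_2^2\]
for every $K^j\delta$-block $(\Theta,W)$ and every $F$ in $\F_\delta(\Theta)$. For such a block, with $\eta=K^j\delta$, the definition of $\kappa$ gives
\begin{equation}\label{est:knapp used}
(\eta|W|)^{1-2/p}\,\frac\delta\eta=\delta\,|W|^{1-2/p}\eta^{-2/p}\leq\delta\kappa.
\end{equation}
When $j=0$, the spectrum of $F$ has measure at most $2\delta|W|$. So Bernstein's inequality and (\ref{est:knapp used}) show that $A_0\leq C$.

When $j\geq1$, normalise the block and apply Proposition \ref{prop:step} with $K^{-j}$ in place of $\delta$. Then return to the original variables. By (\ref{eq:rescale}) and (\ref{est:knapp used}), the first term is at most $C_Ke^{Cj}\delta\kappa\norm{F}_2^2$. By Lemma \ref{lem:cells} (iii), all cells and atoms belong to $K^{j-1}\delta$-blocks. Using (\ref{eq:orthogonal}), we obtain
\[A_j\leq C_Ke^{Cj}+C(\log K)^2A_{j-1}.\]
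Fix $K$ so large that $e^C+C(\log K)^2\leq K^\epsilon$. Then $A_j\leq C_\epsilon K^{\epsilon j}$ by induction.

The pair $(\Omega_0,\Omega)$ is an $\eta$-block whenever $\eta\geq L$. Take the least $j\geq0$ with $K^j\delta\geq L$, so that $K^j\leq K(1+LT)$. The function $F(x,t)=\omega(t/T)U(t)f(x)$ belongs to $\F_\delta(\Omega_0)$ and satisfies $\delta\norm{F}_2^2\leq C\norm{f}_2^2$. Moreover $|F|\geq|U(t)f|$ when $|t|\leq T$. This gives the required bound for $N_p(T)$.

Finally, suppose that $d\leq4$ and $2\leq p<3$. Lemma \ref{lem:flat} (ii) implies that $\kappa_3(T)\leq C\Lambda(1/T)^{1/3}T^{2/3}$, and Plancherel's theorem gives $N_2(T)^2\leq CT$. By interpolation,
\[N_p(T)^2\leq C_\epsilon(1+LT)^\epsilon\Lambda(1/T)^{1-2/p}T^{2/p}\leq C_\epsilon(1+LT)^\epsilon\kappa_p(T).\qedhere\]
\end{proof}

\section{Proof of the global estimates}\label{s:global}

In this section we prove Theorem \ref{th:global} (i), and constants may now depend on $\phi$ and $\Omega$. The loss in Theorem \ref{th:local} is removed by interpolating with Lemma \ref{lem:decay}. We use the bilinear formulation of M.~Keel and T.~Tao \cite{KT} together with a Whitney decomposition in time, as in \cite[Section 4]{Ta}.

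The hypothesis forces $\alpha>0$. Suppose first that $q=r=p$, so that $p>\max\{3,2+2/\alpha\}$. Choose $p_0$ strictly between these two numbers. Then $\kappa_{p_0}(T)$ is bounded, and hence
\[N_{p_0}(\lambda)^2\leq C_\epsilon\lambda^\epsilon\qquad\forall\lambda\geq1.\]
Given intervals $I$ and $J$, define
\[B_{I,J}(F,G)=\int_J\int_I\langle U(s)^*F(s),U(t)^*G(t)\rangle\dd s\dd t.\]
By duality, it suffices to show that $B_{\R,\R}$ is bounded on $L^{p'}\times L^{p'}$.

The plane is the essentially disjoint union of two families of dyadic squares $I\times J$. The first consists of the unit squares for which $I$ and $J$ are equal or adjacent. The second consists of the squares of side $\lambda\geq1$ for which $I$ and $J$ are not adjacent but have adjacent parents. At each scale, every interval occurs in a bounded number of squares.

For the first family, the Cauchy--Schwarz inequality bounds the norm of $B_{I,J}$ by $N_p(1)^2$. For the second, fix $\beta$ as in Lemma \ref{lem:decay}. Since $I$ and $J$ are at distance at least $\lambda$,
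\[|B_{I,J}(F,G)|\leq C\lambda^{-\beta}\norm{F}_1\norm{G}_1,\qquad
|B_{I,J}(F,G)|\leq C_\epsilon\lambda^\epsilon\norm{F}_{p_0'}\norm{G}_{p_0'}.\]
If $\epsilon$ is small enough, interpolation gives
\[|B_{I,J}(F,G)|\leq C\lambda^{-\beta'}\norm{F}_{L^{p'}(I\times\R^d)}\norm{G}_{L^{p'}(J\times\R^d)}\]
for some $\beta'>0$. Because $p'\leq2$, the sum over the squares of side $\lambda$ is at most $C\lambda^{-\beta'}\norm{F}_{p'}\norm{G}_{p'}$. This is summable over the dyadic numbers $\lambda\geq1$, and the case $q=r$ follows.

In general, let $\vartheta=1-2/r+2/q$ and $p=\vartheta q$. Then $0<\vartheta\leq1$ and
\[\frac1q=\frac\vartheta p,\qquad\frac12-\frac1r=\vartheta\Big(\frac12-\frac1p\Big).\]
So the pair $(p,p)$ satisfies the hypothesis of (i). Interpolating between this estimate and the $L^\infty(\R;L^2)$ bound given by Plancherel's theorem completes the proof.

\section{The sharpness of the main theorems}\label{s:sharp}

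The next proposition is Knapp's example. It gives both the lower bound in Theorem \ref{th:local} and part (ii) of Theorem \ref{th:global}.

\begin{proposition}\label{prop:knapp}
Suppose that $W$ is $\eta$-flat and that $f=1_W$. If $T\geq1/\eta$ then
\[\norm{U(t)f}_{L^q([-T,T];L^r(\R^d))}\geq c\,|W|^{1/2-1/r}\eta^{-1/q}\norm{f}_2,\]
where $c$ depends only on $d$.
\end{proposition}

\begin{proof}
Let $v$ be the gradient of the affine function in the definition of flatness. Suppose that $|t|\leq1/(2\eta)$ and that $2(x+tv)$ lies in the polar body of $W-W$. Then the phase $x\cdot\xi+t\phi(\xi)$ varies by at most $1$ on $W$, and so $|U(t)f(x)|\geq|W|\cos1$. By John's theorem, the polar body has volume at least $c/|W|$.
\end{proof}

\begin{remark}\label{rem:edge}
Theorem \ref{th:global} cannot be deduced from pointwise decay of the kernel. Suppose that $d\geq3$, that $\Omega$ is the ball of radius $2$ and that
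\[\phi(\xi)=|\xi|^2+\max\{|\xi|-1,0\}.\]
Then $\alpha(\phi)=d/2$. Let $\chi$ be a smooth radial cutoff, supported in the interior of $\Omega$ and equal to $1$ near the closed unit ball. The image of $\chi\dd\xi$ under $\phi$ has a density with a jump at $1$. Hence $\int\chi e^{it\phi}\dd\xi$ decays exactly like $|t|^{-1}$.
\end{remark}

\begin{remark}
Lemma \ref{lem:flat} (i) shows that adding a convex function to $\phi$ cannot decrease $\alpha(\phi)$. Thus, whenever $\alpha(\phi)\leq2$, the estimates of Theorem \ref{th:global} (i) survive every convex Lipschitz perturbation of $\phi$, however large or rough.
\end{remark}

\begin{remark}
To reach exponents $p<3$ by the present method, one would use a $4$-linear estimate and would need Proposition \ref{prop:line} with planes in place of lines. That statement is false. Suppose that $d=2$ and that $\phi(\xi)=|\xi|$ is smoothed at a scale much smaller than $h$. Then about $\sqrt K$ cells meet the ball $B(0,h)$, and the functions $G_z$ may all be equal. We do not know whether Theorem \ref{th:local} holds for all $p<3$ when $d\geq5$.
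\end{remark}

\section{Application to convex bodies}\label{s:bodies}

In this section we extend Theorem \ref{th:known}, apart from its endpoint, to arbitrary convex bodies in low dimensions. If $\B$ is a convex body in $\R^n$, where $n\geq2$, let $\alpha(\B)$ be the supremum of the numbers $a$ such that all caps of depth $\eta$ have surface measure $O(\eta^a)$.

\begin{corollary}\label{cor:bodies}
Suppose that $1<s\leq2$, that $p<\infty$ and that $\alpha=\alpha(\B)$. The estimate
\begin{equation}\label{est:body}
\Vert\widehat{f\sigma}\Vert_{L^p(\R^n)}\lesssim\norm{f}_{L^s(\sigma)}
\end{equation}
holds if $p>s'(1+1/\min\{\alpha,2\})$ and fails if $p<s'(1+1/\alpha)$. If $n\leq5$ then $\alpha\leq2$, and these two thresholds coincide.
\end{corollary}

\begin{proof}
Cover $\partial\B$ by finitely many rotated graphs of convex Lipschitz functions $\phi$ over closed balls in $\R^{n-1}$. On each graph, $\sigma$ is comparable to $\mathrm{d}\xi$. By Lemma \ref{lem:flat} (i), the graph over an $\eta$-flat body lies in a cap of depth $C\eta$. Hence $\alpha\leq\alpha(\phi)\leq(n-1)/2$. Theorem \ref{th:global} (i) now gives (\ref{est:body}) when $s=2$, and interpolation with the trivial $L^1\to L^\infty$ bound gives the other values of $s$.

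Conversely, suppose that $S$ is a cap of depth $\eta$, and let $V$ be the part of $\B$ within distance $\eta$ of the same hyperplane. The orthogonal projections of $V$ and $S$ onto that hyperplane coincide, so $|V|\leq\eta\,\sigma(S)$. On the polar body of $V-V$ we have $|\widehat{1_S\sigma}|\geq c\,\sigma(S)$. Thus (\ref{est:body}) implies that $\sigma(S)^{1/s'}\lesssim(\eta\,\sigma(S))^{1/p}$, which forces $p\geq s'(1+1/\alpha)$.
\end{proof}

\section{Application to the wave equation}\label{s:wave}

Finally, suppose that $d\geq2$ and that $\rho$ is any norm on $\R^d$, with unit ball $\B$. Consider the half wave equation
\[i\partial_tu+\rho(D)u=0,\qquad u(0)=g.\]

\begin{corollary}
Suppose that $2<r\leq q<\infty$, $\alpha=\alpha(\B)$ and $\mu=\frac d2-\frac dr-\frac1q$. The estimate
\[\norm{u}_{L^q(\R;L^r(\R^d))}\lesssim\norm{g}_{\dot H^\mu}\]
holds if $\frac1q<\min\{\alpha,2\}\left(\frac12-\frac1r\right)$ and fails if $\frac1q>\alpha\left(\frac12-\frac1r\right)$. If $d\leq5$ then $\alpha\leq2$ for every norm, and these two thresholds coincide.
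\end{corollary}

\begin{proof}
By Littlewood--Paley theory and scaling, it suffices to treat data with spectrum in a fixed annulus. Cover the annulus by finitely many closed balls $\Omega$ that avoid the origin, and let $\phi$ be the restriction of $\rho$ to one of them.

Suppose that $W\subseteq\Omega$ is $\eta$-flat. Since $\rho$ is homogeneous, Lemma \ref{lem:flat} (i) provides a vector $v$ such that $\max_{\zeta\in\B}v\cdot\zeta=1$ and $\rho(\xi)-v\cdot\xi\leq C\eta$ on $W$. So $W$ lies in a truncated cone over a cap of $\B$ of depth $C\eta$. Hence $\alpha(\phi)\geq\alpha$, and Theorem \ref{th:global} (i) applies.

Conversely, suppose that $S$ is a cap of small depth $\eta$ whose supporting hyperplane is $\{v\cdot\zeta=1\}$. The convex body
\[W=\{\xi:\rho(\xi)\leq1,\ v\cdot\xi\geq\tfrac14,\ \rho(\xi)-v\cdot\xi\leq C\eta\}\]
is $C\eta$-flat for $\rho$ and lies in a fixed annulus. It contains $t\zeta$ whenever $\zeta\in S$ and $\frac12\leq t\leq1$, so $|W|\geq c\,\sigma(S)$. Proposition \ref{prop:knapp} now gives the necessary condition. The last assertion holds because $\alpha\leq(d-1)/2$.
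\end{proof}

\end{document}
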